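\documentclass[12pt]{article}
\usepackage[top=1.3in, bottom=1.3in, left=1in, right=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}{Remark}

\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}
\title{Characters, branch groups and embeddings of amenable groups into groups with AF $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every countable virtually torsion-free amenable group is a subgroup of a finitely generated group, and also of a simple group, whose $C^*$-algebra is approximately finite-dimensional (AF). In general, a countable group admits such embeddings if and only if it embeds into a countable amenable group whose $C^*$-algebra has trivial $K_1$ and torsion-free $K_0$. With AF weakened to real rank zero, both embeddings exist for all countable amenable groups. The simple groups that we construct have only two indecomposable characters, and so generate the hyperfinite II$_1$ factor in exactly one way. Finite generation is obtained with the help of a branch group.
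\end{abstract}

\section{Introduction.}
This article has two aims. The first is to place an arbitrary countable amenable group inside a simple amenable group with only two indecomposable characters. The second, and the main one, is to use these groups, together with a branch group acting on the ternary tree, to find out how much of the hyperfiniteness of amenable groups survives in the operator norm.

By a theorem of Connes \cite{Connes}, every II$_1$ factor representation of a countable amenable group $G$ generates the Murray-von Neumann hyperfinite factor $\mathfrak R$. Up to $\aut(\mathfrak R)$, such a representation is determined by its character. In this way Dudko and Grigorchuk \cite{DG} obtained $2^{\aleph_0}$ different embeddings of each countable amenable branch group into the unitary group $U(\mathfrak R)$. In these embeddings the group is approximated by finite-dimensional algebras in the trace norm.

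For the operator norm, the counterpart of hyperfiniteness is the AF property. The algebra $C^*(G)$ is AF when $G$ is locally finite, and Effros conjectured the converse. The paper \cite{Mou} records this conjecture as open, along with a stronger one, in which $G$ is amenable and $C^*(G)$ is only assumed to have real rank zero. Kaniuth \cite{Kan} proved the stronger conjecture for nilpotent groups, and Scarparo \cite{Sca} for finitely generated elementary amenable groups. Moutzouris \cite{Mou} showed that real rank zero forces every elementary amenable normal subgroup of finite Hirsch length to be locally finite. Torsion-free amenable groups lie at the opposite extreme, since their $C^*$-algebras have no non-trivial projections \cite{HK}.

On the other hand, following the work of Ozawa, R\o rdam and Sato \cite{ORS} and of Tikuisis, White and Winter \cite{TWW}, Schafhauser \cite{Sch} proved that $C^*(G)$ is a subalgebra of an AF algebra for every countable amenable group $G$ (see also \cite{Sch26}). It is natural to ask whether such an inclusion can come from an inclusion of groups. In other words, which groups are subgroups of groups with AF $C^*$-algebra? According to the conjecture of Effros, only the locally finite ones should be.

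We show that, besides amenability, the only possible obstruction is $K$-theoretic, and that it is absent for a large class of groups. This class contains all countable torsion-free amenable groups, for instance $\ZZ^n$ and the Basilica group, as well as all polycyclic and all finitely generated metabelian groups. For real rank zero there is no obstruction at all. In both cases the ambient group can be chosen simple, or alternatively finitely generated. In particular, both conjectures fail, even for elementary amenable groups.

The simple groups are towers of wreath products. They are built from the wreath powers of P.~Hall \cite{Hall} and from the acyclic groups of Mather and Berrick \cite{Mather,Berrick}. As in \cite{ORS}, the structure of the algebra is then obtained from the classification of simple nuclear $C^*$-algebras. Simple augmentation ideals go back to \cite{BHPS}, and locally finite groups with just-infinite $C^*$-algebra appear in \cite{GMR,BGS}. For finite generation we use an embedding device of B.~H. and H.~Neumann \cite{NN}, in the form given to it by Bartholdi and Erschler \cite{BE14}. We combine it with their inverted orbits \cite{BE12} and with a version of Berg's technique \cite{Berg}.

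Section \ref{SecPre} collects the known results that we need, and Subsection \ref{SubsecMain} states the main results. Section \ref{SecK} contains the computations in $K$-theory. The simple groups are constructed in Section \ref{SecSimple} and the finitely generated ones in Section \ref{SecFG}.

\section{Preliminaries.}\label{SecPre}
\subsection{Characters and group $C^*$-algebras.}\label{SubsecAlg}
Groups are discrete, $e$ is the identity element, and $[g,h]=ghg^{-1}h^{-1}$. A \emph{character} is a positive definite class function equal to $1$ at $e$. The extreme characters are called \emph{indecomposable}. They are those whose GNS representation generates a finite factor.

We write $C^*(G)$ for the full group $C^*$-algebra and $\tau$ for the trace on it given by the regular character $\delta_{e,g}$. If $H<G$, then $C^*(H)\subset C^*(G)$. The \emph{augmentation ideal} is the kernel of the trivial representation, and $C^*(G)$ is its unitization. For a countable amenable group $G$ the trace $\tau$ is faithful, and $C^*(G)$ is nuclear and satisfies the universal coefficient theorem (UCT) \cite{Tu}. If $C^*(G)$ is AF, then $G$ is amenable \cite{Lance}.

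A separable $C^*$-algebra is \emph{AF} if each of its finite subsets can be approximated in norm, arbitrarily well, by elements of a finite-dimensional $C^*$-subalgebra. It has \emph{real rank zero} if self-adjoint elements with finite spectrum are dense among the self-adjoint elements. Both properties pass to unitizations, and hold for an algebra if and only if they hold for a full corner of it. Both are \emph{local}: an algebra has the property if its finite subsets can be approximated by subalgebras that have it. If an ideal $\mathcal J\subset\mathcal A$ and the quotient $\mathcal A/\mathcal J$ have real rank zero, and $K_0(\mathcal A)\to K_0(\mathcal A/\mathcal J)$ is onto, then $\mathcal A$ has real rank zero \cite[3.14 and 3.15]{BP}.

For a projection $Q$ and a positive element $x$ we write $Q\precsim x$ if $Q=y^*xy$ for some $y$. The direct sum of $N$ copies of $Q$ is denoted by $N\cdot Q$.

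\subsection{Simple nuclear $C^*$-algebras.}
An algebra is \emph{$\mathcal Z$-stable} if it absorbs the Jiang-Su algebra \cite{JS} tensorially. This notion will be used only through the following known facts.

\begin{Th}\label{ThKnown} Let $\mathcal A$ be a unital, separable, simple, nuclear, infinite-dimensional $C^*$-algebra.
\begin{itemize}
\item[$1)$] Assume that for every $k\in\mathbb N$, $\epsilon>0$, finite set $\mathcal F\subset\mathcal A$ and nonzero positive $x\in\mathcal A$ there is a $*$-homomorphism $\varphi:M_k(\CC)\to\mathcal A$ such that $1-\varphi(1)\precsim x$ and $\|\varphi(m)y-y\varphi(m)\|<\epsilon$ for $\|m\|\leqslant1$, $y\in\mathcal F$. Then $\mathcal A$ is $\mathcal Z$-stable.
\item[$2)$] If $\mathcal A$ is $\mathcal Z$-stable, has a unique tracial state, and contains nonzero projections of arbitrarily small trace, then $\mathcal A$ has real rank zero.
\item[$3)$] If, in addition to the assumptions of $2)$, $\mathcal A$ satisfies the UCT, $K_1(\mathcal A)=0$ and $K_0(\mathcal A)$ is torsion-free, then $\mathcal A$ is AF.
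\item[$4)$] If $\mathcal A$ is $\mathcal Z$-stable and a finite group $K$ acts on a finite set $Z\neq\varnothing$, then $\mathcal A^{\otimes Z}\rtimes K$ is a finite direct sum of simple $\mathcal Z$-stable algebras.
\end{itemize}
\end{Th}
\noindent Part $1)$ is a special case of \cite[Theorem 4.1]{HO}, part $2)$ is in \cite[Section 7]{Ror}, and part $4)$ combines \cite{HW} and \cite{Rie}. In part $3)$ the nonzero positive elements of $K_0(\mathcal A)$ are those of positive trace \cite{Ror}, and the trace has dense range. So $K_0(\mathcal A)$ is unperforated and has Riesz interpolation. By \cite{EHS} it is the ordered $K_0$-group, with order unit, of a simple AF algebra with a unique trace. That algebra is $\mathcal Z$-stable \cite{JS}, and hence isomorphic to $\mathcal A$ by the classification theorem for algebras with a unique trace (see \cite[Section 6]{TWW}).

\subsection{Wreath products and $K$-theory.}
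If $K$ acts on a set $Y$, then $H\wr_YK=(\bigoplus_YH)\rtimes K$. We omit $Y$ for the regular action and for the natural action of $\sym(n)$. For brevity, put $K_*(G)=K_*(C^*(G))$.

\begin{Th}\label{ThKnownK} Assume that all groups below are countable and amenable.
\begin{itemize}
\item[$1)$] Let $\mathcal B$ be a separable nuclear $C^*$-algebra such that the unital inclusion $\CC\to C^*(H)$ extends to a $KK$-equivalence $\CC\oplus\mathcal B\to C^*(H)$. For a countable $K$-set $Y$ one has
$$K_*(H\wr_YK)\cong K_*(K)\oplus\bigoplus_{Z}K_*(\mathcal B^{\otimes Z}\rtimes K_Z),$$
where $Z$ runs over representatives of the orbits of finite non-empty subsets of $Y$, and $K_Z$ is the set stabilizer of $Z$.
\item[$2)$] For an amalgam $H=H_1*_{H_0}H_2$ there is a cyclic exact sequence
$$\cdots\to K_i(H_0)\to K_i(H_1)\oplus K_i(H_2)\to K_i(H)\to K_{i-1}(H_0)\to\cdots,$$
in which the first two maps are induced, up to sign, by the inclusions.
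\item[$3)$] If $N\lhd H$ and $B=H/N$ is torsion-free, there is a spectral sequence with $E^2_{ij}=\mathrm H_i(B;K_j(N))$ converging to $K_{i+j}(H)$. The action on $K_j(N)$ is by conjugation.
\item[$4)$] Assume that for every finitely generated $H<B$ there are a homomorphism $\varphi:H\to B$ and $u\in B$ with $h=[u,\varphi(h)]$ for all $h\in H$. Then $\mathrm H_i(B;\ZZ)=0$ for $i>0$.
\end{itemize}
\end{Th}
\noindent Part $1)$ is due to Chakraborty, Echterhoff, Kranz and Nishikawa \cite{CEKN}, part $2)$ to Pimsner \cite{Pim}, and part $4)$ to Berrick \cite{Berrick}. In part $3)$, $C^*(H)$ is stably isomorphic to a crossed product of the stabilization of $C^*(N)$ by $B$ \cite{PR}. Its $K$-theory is given by the Baum-Connes isomorphism \cite{HK}, and the spectral sequence comes from the skeleta of the classifying space of $B$ \cite[Section 6]{Kas}.

\subsection{The main results.}\label{SubsecMain}
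\begin{Def} Let $\mathfrak K$ be the class of countable amenable groups $G$ such that $K_1(G)=0$ and $K_0(G)$ is torsion-free.
\end{Def}

\begin{Th}\label{ThSimple} Every countable amenable group $G$ embeds into a countable simple amenable group $\Lambda$ with the following properties.
\begin{itemize}
\item[$1)$] The only indecomposable characters on $\Lambda$ are the trivial and the regular one. Up to $\aut(\mathfrak R)$, there is exactly one embedding $\Lambda\to U(\mathfrak R)$ whose image generates $\mathfrak R$.
\item[$2)$] The augmentation ideal is the only non-trivial closed ideal of $C^*(\Lambda)$.
\item[$3)$] The algebra $C^*(\Lambda)$ has real rank zero. If $G\in\mathfrak K$, it is AF.
\end{itemize}
If $G$ is elementary amenable, then so is $\Lambda$.
\end{Th}

\begin{Th}\label{ThFG} Every countable amenable group $G$ embeds into an amenable group $\Gamma$, generated by six involutions, such that $C^*(\Gamma)$ has real rank zero, and is AF if $G\in\mathfrak K$.
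\end{Th}
\noindent By Scarparo's theorem, an infinite group $\Gamma$ of this kind cannot be elementary amenable. A countable group with AF $C^*$-algebra belongs to $\mathfrak K$, so the two theorems give:

\begin{Co}\label{CoMain} For a countable group $G$ the following are equivalent:
\begin{itemize}
\item[$1)$] $G$ embeds into a countable group with AF $C^*$-algebra;
\item[$2)$] $G$ embeds into a countable simple group with AF $C^*$-algebra;
\item[$3)$] $G$ embeds into a finitely generated group with AF $C^*$-algebra;
\item[$4)$] $G$ embeds into a group from $\mathfrak K$.
\end{itemize}
\end{Co}

\begin{Th}\label{ThTF} Let $G$ be a countable amenable group. Assume that in some finite index subgroup of $G$ the elements of finite order generate a locally finite group. Then $G$ satisfies the conditions of Corollary \ref{CoMain}. In particular, this holds if $G$ is virtually torsion-free.
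\end{Th}
\noindent The assumption on torsion is not a necessary one (see Remark \ref{RemBranch}). We do not know whether it can be dropped altogether.

\section{On the class $\mathfrak K$: the proof of Theorem \ref{ThTF}.}\label{SecK}
\subsection{Wreath products and wreath powers.}
The class $\mathfrak K$ contains the finite groups. It is closed under increasing unions and under direct products with finite groups.

\begin{Lm}\label{LmWreath} If $H,K\in\mathfrak K$ and $K$ acts on a countable set $Y$ with finite stabilizers, then $H\wr_YK\in\mathfrak K$.
\end{Lm}
\begin{proof} The trivial representation gives a splitting $K_0(H)=\ZZ[1]\oplus M$. The countable torsion-free abelian group $M$ embeds into $\mathbb R$, so $M\cong K_0(\mathcal B)$ for an AF algebra $\mathcal B$ by \cite{EHS} (take $\mathcal B=0$ if $M=0$). By the UCT, $\mathcal B$ satisfies the assumption of Theorem \ref{ThKnownK}, part $1)$. The groups $K_Z$ are finite. If $\mathcal B_n$ are finite-dimensional algebras exhausting $\mathcal B$, then the algebras $\mathcal B_n^{\otimes Z}\rtimes K_Z$ exhaust $\mathcal B^{\otimes Z}\rtimes K_Z$. Thus the latter algebra is AF, and the lemma follows.
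\end{proof}

Next we recall Hall's wreath power of a countable amenable group $H$. Consider the set of sequences $(x_i)_{i\in\ZZ}$ in $H$ with $x_i=e$ for all but finitely many $i$. For $h\in H$ and $k\in\ZZ$, let $h^{(k)}$ be the permutation of this set which replaces $x_k$ by $hx_k$ if $x_i=e$ for all $i>k$, and fixes the sequence otherwise. Let $W$ be the group generated by all $h^{(k)}$, and $W_{m,n}$ the subgroup generated by those with $m\leqslant k\leqslant n$. The conjugates of $W_{m,n-1}$ by distinct elements $h^{(n)}$ have disjoint supports and do not change $x_n$. Hence
\begin{equation}\label{EqW}W_{m,n}\cong W_{m,n-1}\wr H.\end{equation}
The shift gives an automorphism $\theta$ of $W$ with $\theta(h^{(k)})=h^{(k+1)}$. The induced action on the coordinates $(x_i)_{i\geqslant m}$ gives an endomorphism $\rho_m$ of $W$, which fixes $h^{(k)}$ for $k\geqslant m$ and sends it to $e$ for $k<m$.

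Adjoining $\theta$ to $W$ would create a class in $K_1$, so we adjoin two involutions instead. Put
$$\alpha(x,y)=(y,x),\qquad\beta(x,y)=(\theta y,\theta^{-1}x),\qquad D(H)=(W\times W)\rtimes(\langle\alpha\rangle*\langle\beta\rangle).$$
The group $D(H)$ is amenable, and $\beta\alpha=\theta\times\theta^{-1}$. We identify $H$ with $H^{(0)}\times\{e\}$. By \eqref{EqW}, the conjugate $L=H^{(-1)}\times\{e\}$ of $H$ has the property that the subgroups $hLh^{-1}$, $h\in H$, generate their direct sum.

\begin{Lm}\label{LmD} If $H\in\mathfrak K$, then $D(H)\in\mathfrak K$.
\end{Lm}
\begin{proof} The group $D(H)$ is the amalgam over $W^2=W\times W$ of $D_\alpha=W^2\rtimes\langle\alpha\rangle$ and $D_\beta=W^2\rtimes\langle\beta\rangle$. Both are isomorphic to $W\wr\sym(2)$, because $\beta$ is conjugate to $\alpha$ by $\theta\times\id$. By \eqref{EqW} and Lemma \ref{LmWreath}, the groups $W,W^2,D_\alpha,D_\beta$ belong to $\mathfrak K$. Hence $K_1(D(H))$ is the kernel, and $K_0(D(H))$ the cokernel, of the map
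$$j=(j_\alpha,-j_\beta):K_0(W^2)\to K_0(D_\alpha)\oplus K_0(D_\beta).$$
The source and the target are torsion-free. So it is enough to prove that $j\otimes\Bbbk$ is injective for every prime field $\Bbbk$.

Let $y$ lie in the kernel of $j\otimes\Bbbk$. The standard embedding $C^*(D_\alpha)\to M_2(C^*(W^2))$ sends $x\in C^*(W^2)$ to $\mathrm{diag}(x,\alpha(x))$. Therefore $y+\alpha_*y=0$. Likewise $y+\beta_*y=0$, and so $y$ is invariant under $\theta\times\theta^{-1}$.

For some $n$ the class $y$ comes from $W_{-n,n}\times W_{-n,n}$, and so it is fixed by $\rho_{-n}\times\id$. By invariance it also comes from $\theta^{-2n-1}(W_{-n,n})\times W$. On this subgroup $\rho_{-n}\times\id$ coincides with $\triv\times\id$, where $\triv$ is the trivial endomorphism. Thus $y=(\triv\times\id)_*y$, and symmetrically $y=(\id\times\triv)_*y$. It follows that $y$ is a multiple of $[1]$. Applying the trivial representation of $D_\alpha$ to $j_\alpha y=0$, we get $y=0$.
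\end{proof}

\subsection{The proof of Theorem \ref{ThTF}.}\label{SubsecTF}
We verify condition $4)$ of Corollary \ref{CoMain}. If $G_1$ has index $m$ in $G$, then $G$ embeds into $G_1\wr\sym(m)$. By Lemma \ref{LmWreath} we may therefore assume that $G$ has a locally finite normal subgroup with torsion-free quotient. We describe two ways to enlarge a pair $N\lhd H$, where $H$ is countable and amenable, $N$ is locally finite, and $H/N$ is torsion-free.

\emph{First step.} Let $C(H)$ be the group of functions $\ZZ\to H$ which equal $e$ near $-\infty$ and are constant near $+\infty$. It is an increasing union of finite powers of $H$. Put $H^+=C(H)\rtimes\ZZ$, where a generator $u$ acts by the left shift, and identify $H$ with the functions supported at $0$. Let $\varphi(h)$ be equal to $h$ at the positive integers and to $e$ elsewhere. Then
\begin{equation}\label{EqBinate}h=[u,\varphi(h)]\quad\text{for all }h\in H.\end{equation}
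The normal subgroup $C(N)$ of $H^+$ is locally finite and meets $H$ in $N$. The quotient by it is the torsion-free group $(H/N)^+$.

\emph{Second step.} Let $H$ act on itself by left translations. Let $\Sigma$ be the group of permutations of $H$ which, for some finite subgroup $E<N$, preserve every coset $Ex$. It is a directed union of Cartesian powers of finite groups, hence locally finite. It is normalized by $H$, and $\Sigma\cap H=N$.

Given $h\in H$ and a finite subgroup $E<N$, put $E'=\langle E,hEh^{-1}\rangle$. The two actions of $E$ on a coset $E'x$, by $g$ and by $hgh^{-1}$, are free and therefore isomorphic. So there is $\pi\in\Sigma$ with $\pi g\pi^{-1}=hgh^{-1}$ for all $g\in E$. Choose one such $\pi$ for each pair $(h,E)$, and let $N'$ be generated by $N$ and the $H$-conjugates of the chosen elements. The new pair is $N'\lhd N'H$, and its quotient is still $H/N$.

Starting from $G$, apply the two steps alternately, and let $N_\infty\lhd H_\infty$ be the union of the resulting pairs. The group $B=H_\infty/N_\infty$ is torsion-free. By \eqref{EqBinate} and Theorem \ref{ThKnownK}, part $4)$, it has the homology of a point. By the second step, conjugation by an element of $H_\infty$ agrees on each finite subgroup of $N_\infty$ with an inner automorphism of $N_\infty$. Hence $B$ acts trivially on $K_*(N_\infty)$. The spectral sequence of Theorem \ref{ThKnownK} now gives $K_*(H_\infty)\cong K_*(N_\infty)$. Since $N_\infty$ is locally finite, $H_\infty\in\mathfrak K$.\qed

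\section{Simple groups with two characters: the proof of Theorem \ref{ThSimple}.}\label{SecSimple}
\subsection{The construction.}
We first choose a countable amenable group $H\supset G$ whose abelianization is a torsion group. If $G\in\mathfrak K$, take $H=G$. Indeed, a homomorphism $G\to\mathbb Q$ which is nonzero on $g$ would map $[g]\in K_1(G)$ to a nonzero element of $K_1(\mathbb Q)\cong\mathbb Q$. Otherwise, let $H$ be the union of $G<G^+<G^{++}<\cdots$, which is perfect by \eqref{EqBinate}. Now put
$$H_1=H\times\sym(3),\qquad H_{n+1}=D(H_n)\wr\sym(n!),\qquad\Lambda=\bigcup_nH_n,$$
where $D(H_n)$ is embedded into $H_{n+1}$ \emph{diagonally}. The group $\Lambda$ is amenable and contains all finite groups. It is elementary amenable if $G$ is. By Lemmas \ref{LmWreath} and \ref{LmD}, it belongs to $\mathfrak K$ if $G$ does. We will use two more properties.
\begin{itemize}
\item[(a)] For every $n$ there is a conjugate $L_n=u_nH_nu_n^{-1}$ of $H_n$ in $\Lambda$ such that the subgroups $hL_nh^{-1}$, $h\in H_n$, generate their direct sum.
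\item[(b)] For all $n$ and $q$ the group $\Lambda$ contains a copy of $H_n\wr\sym(q)$ in which the diagonal is $H_n$.
\end{itemize}
Property (a) holds already in $D(H_n)$. For (b), take $m\geqslant\max(n,q)$ and divide the $m!$ coordinates of $H_{m+1}$ into $q$ equal blocks.

\begin{Lm} The group $\Lambda$ is simple.
\end{Lm}
\begin{proof} The group $H_{n+1}$ is generated by copies of $H_n$ and by involutions. So all $H_n$ have torsion abelianization. Let $h\in H_n$ and $m\geqslant n$. In the abelianization of $H_{m+1}$, the element $h$ equals the $m!$-th power of its copy in the first coordinate. This power is trivial for large $m$. Thus $\Lambda$ is perfect.

Let $g\neq e$ belong to a normal subgroup $N$, and let $n$ be such that $g\in H_n$. By (a), $[[g,x],y]=[x^{-1},y]$ for $x,y\in L_n$. So $N$ contains $[L_n,L_n]$, and hence $[H_n,H_n]$. This holds for all large $n$, and therefore $N=\Lambda$.
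\end{proof}

\subsection{Part $1)$.}
Let $\chi$ be an indecomposable character, $\pi$ its GNS representation, and $(\mathcal M,\tr)$ the factor generated by $\pi$. The group $\Lambda$ is simple and contains $(\ZZ/2\ZZ)^d$ for all $d$, so its finite-dimensional unitary representations are trivial. We may therefore assume that $\mathcal M$ has type II$_1$.

Fix $g\neq e$ and $k\in\mathbb N$. Let $(m_{ij})$ be matrix units of a unital copy of $M_k(\CC)$ in $\mathcal M$. In a tracial ultrapower of $\mathcal M$ consider the matrix units
$$f_{ij}=\big(\pi(u_n)m_{ij}\pi(u_n)^*\big)_n,\qquad f'_{ij}=\pi(g)f_{ij}\pi(g)^*.$$
The $\|\cdot\|_2$-distance from $m_{ij}$ to the unit ball of $\pi(H_n)''$ tends to zero. For large $n$ the groups $L_n$ and $gL_ng^{-1}$ commute. Hence the two systems of matrix units commute, and $f_{ii}f'_{ii}$ is a projection of trace $k^{-2}$. It follows that
$$|\chi(g)|=\Big|\sum_i\tr(f_{ii}\pi(g)f_{ii})\Big|=\Big|\sum_i\tr(f_{ii}f'_{ii}\pi(g))\Big|\leqslant\frac1k.$$
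Since $k$ is arbitrary, $\chi$ is the regular character.

An infinite simple group has infinite conjugacy classes, so by \cite{Connes} the regular representation of $\Lambda$ generates $\mathfrak R$. Any two embeddings that generate $\mathfrak R$ have the regular character. Hence they differ by an automorphism of $\mathfrak R$.

\subsection{Part $2)$.}
Fix a rank one projection $P$ in the last summand of $\CC[\sym(3)]=\CC\oplus\CC\oplus M_2(\CC)$, where $\sym(3)<H_1$. The algebraic ideal of $\CC[\Lambda]$ generated by $P$ contains $1-g$ when $g\in\sym(3)$ is a $3$-cycle. Since $\Lambda$ is simple, it contains $1-g$ for all $g\in\Lambda$.

\begin{Lm}\label{LmQ} For every nonzero positive $x\in C^*(\Lambda)$ there are a finite subgroup $F<\Lambda$ and a projection $Q\in\CC[F]$ such that $Q\precsim x$, $Q$ vanishes in all one-dimensional representations of $F$, and $P$ lies in the algebraic ideal of $\CC[\Lambda]$ generated by $Q$.
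\end{Lm}
\begin{proof} We may assume that $\tau(x)=1$. Choose $x_0\in\CC[\Lambda]$ with $\|x-x_0\|<1/2$, supported on a finite set $E\subset H_n$ containing $e$. For $h\in E$, let $F_h$ and $P_h$ be the conjugates of $\sym(3)$ and of $P$ by $hu_n$. By (a), the groups $F_h$ generate their direct product $F$. Put
$$Q=P_e\prod_{h\in E\setminus\{e\}}(1-P_h).$$
For $h\in E\setminus\{e\}$ we have $hQh^{-1}\leqslant P_h$ and $Q\leqslant1-P_h$, so $QhQ=0$. Hence $Qx_0Q=\tau(x_0)Q$ and $\|QxQ-Q\|<1$. Thus $QxQ$ is invertible in the corner of $Q$, which gives $Q\precsim x$.

The factor $P_e$ vanishes in the one-dimensional representations of $F$. Finally, $1-P$ generates $\CC[\sym(3)]$ as an ideal. So the ideal generated by $Q$ contains $P_e$, and hence $P$.
\end{proof}

By the lemma, every nonzero closed ideal of $C^*(\Lambda)$ contains $P$, and therefore contains the augmentation ideal $\mathcal I$. This proves part $2)$.

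\subsection{Part $3)$.}
By part $2)$ the algebra $\mathcal I$ is simple, and $\mathcal A=PC^*(\Lambda)P$ is a full corner of it. The algebra $\mathcal A$ is unital, separable, simple and nuclear. Since the extension of $\mathcal I$ by $\CC$ splits, $\mathcal A$ satisfies the UCT and $K_*(\mathcal A)$ is a direct summand of $K_*(\Lambda)$. We check the remaining assumptions of Theorem \ref{ThKnown}.

\begin{Lm}\label{LmTrace} The only tracial state on $\mathcal A$ is $\tau/\tau(P)$.
\end{Lm}
\begin{proof} A tracial state on the full corner $\mathcal A$ extends to a densely defined, possibly unbounded, trace $\phi$ on $\mathcal I$. Its domain is an algebraic ideal of $C^*(\Lambda)$ containing $P$, so $\psi(g)=\phi(1-g)$ is defined for all $g$. This is a Hermitian class function with $\psi(e)=0$. For $x=\sum c_gg\in\CC[\Lambda]$ with $\sum c_g=0$ we have
$$\phi(x)=-\sum_gc_g\psi(g),\qquad0\leqslant\phi(x^*x)=-\sum_{g,h}\bar c_gc_h\psi(g^{-1}h).$$
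By Schoenberg's theorem, $\exp(-s\psi)$ is a character for every $s>0$. By part $1)$, all characters are constant on $\Lambda\setminus\{e\}$. So $\psi$ has a constant value $c$ there, and $\phi(x)=c\,\tau(x)$ for all $x$ as above. These elements include the dense subset $P\CC[\Lambda]P$ of $\mathcal A$.
\end{proof}

For a prime $q$, let $\ZZ_q<\sym(q)$ be generated by a $q$-cycle, and put $R_q=\frac1q\sum_{z\in\ZZ_q}z$.

\begin{Lm}\label{LmRank} Let $F$ be a finite group, $N\in\mathbb N$, and let $Q\in\CC[F]$ be a projection vanishing in all one-dimensional representations. Identify $F$ with the diagonal of $F\wr\ZZ_q$. Then $N\cdot(QR_q)\precsim Q$ over $\CC[F\wr\ZZ_q]$ for all large primes $q$.
\end{Lm}
\begin{proof} Write $Q=\sum c_gg$ and $C=\sum|c_g|$. Let $\rho$ be an irreducible representation of $F\wr\ZZ_q$, and let $m$ and $m'$ be the ranks of $\rho(Q)$ and $\rho(QR_q)$. We must show that $Nm'\leqslant m$, and we may assume that $m\neq0$. If $\rho$ is induced from $F^q$, then its character vanishes outside $F^q$, and $m'=m/q$.

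Otherwise, since $q$ is prime, $\rho|_{F^q}=\kappa^{\otimes q}$ for an irreducible representation $\kappa$ of $F$, and $\ZZ_q$ acts by cyclic shifts multiplied by roots of unity. The degree $d$ of $\kappa$ is at least $2$, because $m\neq0$. For $g\in F$ and $z\in\ZZ_q\setminus\{e\}$ we have $|\Tr\,\rho(gz)|=|\Tr\,\kappa(g^q)|\leqslant|F|$. Therefore
$$m'\leqslant m/q+C|F|.$$
It remains to see that $m$ is large. Let $Z\lhd F$ be the subgroup on which $\kappa$ is scalar, say $\kappa|_Z=\lambda\cdot\id$. There is $\vartheta<1$, depending only on $F$, such that $|\Tr\,\kappa(g)|\leqslant\vartheta d$ for $g\notin Z$. Since $m=\sum c_g(\Tr\,\kappa(g))^q$, we get
$$\Big|md^{-q}-\sum_{g\in Z}c_g\lambda(g)^q\Big|\leqslant C\vartheta^q.$$
The sum over $Z$ is the rank of $Q$ in $\mathrm{Ind}_Z^F\lambda^q$, divided by $[F:Z]$. This rank is nonzero, because by Frobenius reciprocity every irreducible constituent of $\rho|_F$ occurs in $\mathrm{Ind}_Z^F\lambda^q$. Hence $m\geqslant2^{q-1}/|F|$ for all large $q$, uniformly in $\rho$.
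\end{proof}

\begin{Prop}\label{PropZ} The algebra $\mathcal A$ contains nonzero projections of arbitrarily small trace and is $\mathcal Z$-stable.
\end{Prop}
\begin{proof} In a wreath product given by (b), the projection $PR_q\in\mathcal A$ has normalized trace $1/q$. In particular, $\mathcal A$ is infinite-dimensional.

Let $k,\epsilon,\mathcal F,x$ be as in Theorem \ref{ThKnown}, part $1)$. Take $F$ and $Q\precsim x$ from Lemma \ref{LmQ}, and write $P=\sum_{i=1}^Nx_iQy_i$ with $x_i,y_i\in\CC[\Lambda]$. After a small perturbation of $\mathcal F$ inside $\mathcal A$, there is $n$ such that $\CC[H_n]$ contains $\mathcal F$, $F$ and all $x_i,y_i$. Then $P\precsim N\cdot Q$ over $C^*(H_n)$.

Choose a prime $q\equiv1\pmod k$ to which Lemma \ref{LmRank} applies, and take $H_n\wr\sym(q)$ from (b). The group $\sym(q)$ commutes with $H_n$. It contains the affine group $K=\ZZ_q\rtimes(\ZZ/k\ZZ)$, whose irreducible representations non-trivial on $\ZZ_q$ all have degree $k$. So there is a $*$-homomorphism $\varphi_0:M_k(\CC)\to\CC[K]$ with $\varphi_0(1)=1-R_q$. Put $\varphi=P\varphi_0$. The image of $\varphi$ lies in $\mathcal A$ and commutes with $\mathcal F$. Since $R_q$ commutes with $C^*(H_n)$,
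$$P-\varphi(1)=PR_q\precsim N\cdot(QR_q)\precsim Q\precsim x.$$
If $PR_q=y^*xy$, then $y$ can be replaced by $PyP$. So the relation $PR_q\precsim x$ holds in $\mathcal A$, as required.
\end{proof}

By Theorem \ref{ThKnown}, the algebra $\mathcal A$ has real rank zero, and it is AF if $\Lambda\in\mathfrak K$. The same is then true for $\mathcal I$ and for its unitization $C^*(\Lambda)$. Theorem \ref{ThSimple} is proved.\qed

\section{Finitely generated groups: the proof of Theorem \ref{ThFG}.}\label{SecFG}
We keep the notation $\Lambda,\mathcal I,\mathcal A$ from Section \ref{SecSimple}. We will construct a group $\Gamma\supset\Lambda$ whose $C^*$-algebra is approximated by the algebras in the next lemma.

\subsection{Finite wreath products of $\Lambda$.}
\begin{Lm}\label{LmBlocks} Let a finite group $K$ act on a finite set $Y$. Then $C^*(\Lambda\wr_YK)$ has real rank zero. It is AF if $C^*(\Lambda)$ is AF.
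\end{Lm}
\begin{proof} We have $C^*(\Lambda\wr_YK)=C^*(\Lambda)^{\otimes Y}\rtimes K$, so the second claim follows as in Lemma \ref{LmWreath}. For the first claim, note that $C^*(\Lambda)^{\otimes Y}$ is the linear direct sum of the subalgebras $\mathcal I^{\otimes Z}$, $Z\subset Y$. The algebras $\mathcal J_k=(\sum_{|Z|\geqslant k}\mathcal I^{\otimes Z})\rtimes K$ form a finite chain of closed ideals. The quotient $\mathcal J_k/\mathcal J_{k+1}$ is a direct sum of matrix algebras over the algebras $\mathcal I^{\otimes Z}\rtimes K_Z$ with $|Z|=k$. These are also subalgebras of $\mathcal J_k$, so $K_0(\mathcal J_k)\to K_0(\mathcal J_k/\mathcal J_{k+1})$ is onto. By Subsection \ref{SubsecAlg}, it suffices to prove that for $Z\neq\varnothing$ the full corner $\mathcal D=\mathcal A^{\otimes Z}\rtimes K_Z$ of $\mathcal I^{\otimes Z}\rtimes K_Z$ has real rank zero.

By Theorem \ref{ThKnown}, part $4)$, $\mathcal D$ is a finite direct sum of simple $\mathcal Z$-stable algebras. Each summand has a tracial state, since $\tau$ is faithful. Let $\phi$ be a tracial state on $\mathcal D$. By Lemma \ref{LmTrace}, it restricts to the unique tracial state of $\mathcal A^{\otimes Z}$. In the GNS representation this subalgebra generates a tensor power of a II$_1$ factor, on which non-trivial permutations act by outer automorphisms. So the conditional expectation of $g\in K_Z$ onto this tensor power is zero if $g$ moves a point of $Z$, and is the scalar $\phi(g)$ otherwise. In the second case the average of the $K_Z$-conjugates of $g$ is central in $\mathcal D$. Hence $\phi$ is determined by its restriction to the center.

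Thus each summand has a unique tracial state. It has nonzero projections of arbitrarily small trace, because it contains a unital copy of $\mathcal A^{\otimes Z}$. Now Theorem \ref{ThKnown}, part $2)$, applies.
\end{proof}

\subsection{A branch group.}
Let $T_3$ be the tree of words over $\{0,1,2\}$. Let $a=(0\,1)$, $\sigma=(1\,2)$ and $r=(0\,1\,2)$ act on the first letter. Define four automorphisms fixing the first level by their sections at $0,1,2$:
$$b=(c,a,e),\qquad c=(d,a,e),\qquad d=(b,e,e),\qquad t=(t,e,\sigma).$$
They generate the elementary abelian group $V=\{e,b,c,d\}\times\{e,t\}$. An element of $V$ changes at most the letter following the first nonzero letter. It applies $a$ or $e$ after a $1$, and $\sigma$ or $e$ after a $2$. Put $S=\{a,\sigma\}\cup V$ and $\Gamma_0=\langle S\rangle$. The group $U=\langle\sigma,V\rangle$ is finite, since it fixes the vertex $0$, its sections at $0$ lie in $V$, and its sections at $1$ and $2$ lie in $\langle a,\sigma\rangle$.

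For a vertex $v$, let $r_v$ act as $r$ on the subtree at $v$ and trivially elsewhere.

\begin{Lm}\label{LmRist} The normal closure $N$ of $r$ in $\Gamma_0$ contains $N\times N\times N$. In particular, $r_v\in\Gamma_0$ for all $v$.
\end{Lm}
\begin{proof} Let $t'=r^{-1}tr=(e,\sigma,t)$. Since $[b,t]=e$, the element $[b,t']=(e,[a,\sigma],e)$ lies in $N$. Hence $(e,r,e)\in N$. The conjugates of $V$ by $\langle a,\sigma\rangle$ fix the first level, and their sections at $1$ include all of $S$. So $\{e\}\times N\times\{e\}\subset N$, and it remains to conjugate by $r$.
\end{proof}

Let $\xi=0^\infty\in\partial T_3$. Let $O_m$ be the set of sequences which have only zeros after position $m$, and let $O=\bigcup O_m$. By Lemma \ref{LmRist}, $O$ is the $\Gamma_0$-orbit of $\xi$. The section of $s\in S$ at a long prefix of $x\in O$ is trivial unless $x=\xi$, in which case it lies in $V$. Also, taking the section at $0$ is a bijection of $V$. It follows that
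\begin{equation}\label{EqGerm}\text{every }h\in\Gamma_0\text{ fixing }\xi\text{ agrees near }\xi\text{ with an element of }V.\end{equation}

\subsection{Inverted orbits.}
The \emph{inverted orbit} of a word $\omega=s_1\cdots s_n$ over $S$ is the set $\mathcal O(\omega)=\{s_1\cdots s_i\xi:0\leqslant i\leqslant n\}$. Let $\delta(n)$ be its maximal size over the words of length $n$. The next lemma is an analogue of an estimate for the first Grigorchuk group in \cite{BE12}. Like the arguments of \cite{Gr80,Nek}, it rests on the fact that each element of $V$ acts trivially on open sets arbitrarily close to $\xi$.

\begin{Lm}\label{LmInverted} One has $\delta(n)/n\to0$.
\end{Lm}
\begin{proof} The function $\delta$ is subadditive, so $\delta(n)/n$ has a limit $\gamma\geqslant0$. Put $y_m=0^{m-1}10^\infty$, $y'_m=0^{m-1}110^\infty$ and $Y_m=\{y_m,y_m'\}$. A generator can move a point into or out of $O_m$ only by exchanging $y_m\in O_m$ with $y_m'\notin O_m$. Every element of $V$ preserves $Y_m$, and exchanges its points for at most two of any three consecutive values of $m$.

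Fix $l\in\mathbb N$. For all large $m$, each $h\in\Gamma_0$ of length at most $l$ satisfies $h\xi\notin Y_m$, and by \eqref{EqGerm} one of the following holds:
\begin{itemize}
\item $h\xi\neq\xi$ and $hY_m\cap Y_m=\varnothing$;
\item $h\xi=\xi$ and $h$ acts on $Y_m$ as an element of $V$ that does not depend on $m$.
\end{itemize}
Take a word $\omega=s_1\cdots s_{kl}$ and put $g_i=s_i\cdots s_1$, so that $\mathcal O(\omega)=\{g_i^{-1}\xi\}$. Consider the $k$ blocks of times $\{jl,\ldots,(j+1)l\}$. Divide each block into classes according to the value of $g_i^{-1}\xi$. There are at most $k\delta(l)$ classes in all. Call a class with first time $i$ and last time $i'$ \emph{$m$-active} if $g_{i'}g_i^{-1}$ exchanges $y_m$ and $y'_m$. A class is $m$-active for at most two of three consecutive large values of $m$.

Let $z\in\mathcal O(\omega)\setminus O_m$ and follow the trajectory $g_iz$. By the alternative above, the times in a block at which $g_iz\in Y_m$ form either the empty set or exactly one class. In a block where the trajectory visits $\xi$, it avoids $Y_m$ and so stays in $O_m$. Hence there is an earlier block which it begins outside $O_m$ and ends inside $O_m$. For the corresponding class we have $g_iz=y'_m$ and $g_{i'}z=y_m$. This class is $m$-active, and it determines $z=g_i^{-1}y'_m$.

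Thus $|\mathcal O(\omega)|$ is at most $3^m$ plus the number of $m$-active classes. Averaging over $m,m+1,m+2$ gives
$$\delta(kl)\leqslant3^{m+2}+\tfrac23k\delta(l),$$
where $m$ depends only on $l$. Letting $k\to\infty$ and then $l\to\infty$, we get $\gamma\leqslant\frac23\gamma$.
\end{proof}

\begin{Lm}\label{LmPhi} For every $\epsilon>0$ there is a continuous real function $\Phi$ on $[0,1]^O$, depending on finitely many coordinates, such that $\Phi_0(\eta)=\Phi(\eta)-\eta(\xi)$ does not depend on $\eta(\xi)$ and
$$|\Phi(\eta\circ s)-\Phi(\eta)|\leqslant\epsilon\quad\text{for all }\eta\in[0,1]^O,\ s\in S.$$
\end{Lm}
\begin{proof} Put
$$\Phi(\eta)=\max_\omega\Big(\sum_{x\in\mathcal O(\omega)}\eta(x)-\epsilon|\omega|\Big).$$
The empty word gives a non-negative value. By Lemma \ref{LmInverted}, all long words give negative values, uniformly in $\eta$. So only finitely many words matter. The claim about $\Phi_0$ holds because every inverted orbit contains $\xi$. Since $s\mathcal O(\omega)\subset\mathcal O(s\omega)$ and $\eta\geqslant0$, we have $\Phi(\eta\circ s)\leqslant\Phi(\eta)+\epsilon$. The opposite inequality follows from $s^2=e$.
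\end{proof}

\subsection{The group $\Gamma$.}
The simple group $\Lambda$ is generated by its involutions $\lambda_0,\lambda_1,\ldots$. The points $z_i=0^i20^\infty$ converge to $\xi$ and are fixed by $V$. Define $f:O\to\Lambda$ by $f(z_i)=\lambda_i$ and $f=e$ elsewhere. Inside the unrestricted wreath product $\Lambda^O\rtimes\Gamma_0$ put
$$\Gamma=\langle\Gamma_0,f\rangle=\langle a,\sigma,b,c,t,f\rangle.$$

\begin{Lm}\label{LmLamps} The group $\Gamma$ contains $\bigoplus_O\Lambda$, and hence contains $G$.
\end{Lm}
\begin{proof} Let $v$ be a prefix of $z_i$ of length greater than $i$. Then $r_v$ moves $z_i$ off the support of $f$ and fixes the other points $z_j$. So $fr_vfr_v^{-1}$ equals $\lambda_i$ at $z_i$ and at $r_vz_i$, and equals $e$ elsewhere. Vary $v$ and conjugate by an element taking $z_i$ to $\xi$. We find that for infinitely many $y$ the group $\Gamma$ contains the function equal to $\lambda_i$ on $\{\xi,y\}$ and to $e$ elsewhere.

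Taking commutators, we obtain the functions supported at $\xi$ with value $[\lambda_i,\lambda_j]$. So $\Gamma$ meets the copy of $\Lambda$ at $\xi$ in a non-trivial subgroup normalized by all $\lambda_i$. This subgroup is $\Lambda$, and $\Gamma_0$ is transitive on $O$.
\end{proof}

\begin{Prop}\label{PropBerg} For every $\epsilon>0$ there are a unitary $u\in\CC[\Gamma]$ and a subgroup $\Gamma_\epsilon<\Gamma$, isomorphic to $\Lambda\wr_YK$ with $Y$ and $K$ finite, such that for each $s\in S\cup\{f\}$ the unitary $usu^*$ is within $2\pi\epsilon$ of an element of $\Gamma_\epsilon$ in the norm of $C^*(\Gamma)$.
\end{Prop}
\begin{proof} Let $\Phi$ from Lemma \ref{LmPhi} depend on the coordinates in a finite set $E\ni\xi$. Choose $n$ with $SE\subset O_{n-1}$. For $x\in O_{n-1}$ put $w_x=r_{v1}$, where $v$ is the prefix of $x$ of length $n$. These elements have disjoint supports, so they commute. They fix all $z_i$, because $z_i$ does not contain the letter $1$. Hence they commute with $f$. A generator $s\in S$ has trivial section at $v$ unless $s\in V$ and $x=\xi$. Therefore
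\begin{equation}\label{EqConj}sw_xs^{-1}=w_{sx}\quad\text{for }s\in S,\ x\in E,\text{ unless }s\in V\text{ and }x=\xi.\end{equation}

Write $w_x=\exp(2\pi ih_x)$, where $h_x\in\CC[\langle w_x\rangle]$ is self-adjoint with spectrum $\{0,\frac13,\frac23\}$. Using the joint functional calculus, put
$$u=\exp\big(2\pi i\,\Phi((h_x)_{x\in E})\big),\qquad u_0=\exp\big(2\pi i\,\Phi_0((h_x)_{x\in E\setminus\{\xi\}})\big).$$
Then $u=w_\xi u_0$ and $ufu^*=f$. By \eqref{EqConj}, conjugation by $s\in\{a,\sigma\}$ replaces each $h_x$ by $h_{sx}$. So $\|sus^{-1}-u\|\leqslant2\pi\epsilon$ by Lemma \ref{LmPhi}. An element $s\in V$ fixes $\xi$, so $|\Phi_0(\eta\circ s)-\Phi_0(\eta)|\leqslant\epsilon$. Since $u_0$ does not involve $h_\xi$, we get in the same way $\|su_0s^{-1}-u_0\|\leqslant2\pi\epsilon$. Consequently,
$$\|usu^*-s\|\leqslant2\pi\epsilon\ \text{ for }s\in\{a,\sigma\},\qquad\|usu^*-w_\xi sw_\xi^{-1}\|\leqslant2\pi\epsilon\ \text{ for }s\in V.$$

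The group $K'=\langle a,\sigma,w_\xi Vw_\xi^{-1}\rangle$ is finite. Indeed, on level $n+1$ an element of $V$ has a section in $V$ at $0^{n+1}$, in $\langle a\rangle$ at $0^n1$, in $\langle\sigma\rangle$ at $0^n2$, and trivial sections elsewhere. Conjugation by $w_\xi=r_{0^n1}$ replaces $a$ by $rar^{-1}=\sigma$. So all sections of elements of $K'$ on level $n+1$ lie in the finite group $U$.

It remains to include $f$. Let $h\in\Gamma_0$. If $h\xi\neq\xi$, then the supports of $f$ and $hfh^{-1}$ have finite intersection. If $h\xi=\xi$, then by \eqref{EqGerm} the two functions differ at only finitely many points. Hence there is a finite $K'$-invariant set $Y\subset O$ outside of which the functions $hfh^{-1}$, $h\in K'$, commute pointwise. Replace their values on $Y$ by $e$. We obtain finitely many commuting involutions, which are permuted by $K'$ and lie in $\Gamma$ by Lemma \ref{LmLamps}. Together with $K'$ they generate a finite group $K$. It meets $\Lambda^Y$ trivially and acts on it by permuting the coordinates. The group $\Gamma_\epsilon=\Lambda^Y\rtimes K$ contains $K'$ and $f$, as required.
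\end{proof}

Now we finish the proof of Theorem \ref{ThFG}. An element of $\Gamma$ of length $l$ is within $2\pi l\epsilon$ of the subalgebra $u^*C^*(\Gamma_\epsilon)u$. So, as $\epsilon\to0$, these subalgebras approximate any given finite subset of $C^*(\Gamma)$. By Lemma \ref{LmBlocks} and locality, $C^*(\Gamma)$ has real rank zero, and it is AF if $G\in\mathfrak K$.

Finally, $\Gamma_\epsilon$ is amenable, so it has almost invariant unit vectors $\zeta\in\ell^2(\Gamma)$. For a suitable $\zeta$, each generator of $\Gamma$ moves $u^*\zeta$ by less than $7\epsilon$. Since $\epsilon$ is arbitrary, $\Gamma$ is amenable.\qed

\begin{Rem}\label{RemBranch} The subgroup $N$ from Lemma \ref{LmRist} has finite index in $\Gamma_0$, since $a\in\sigma N$ and $U$ is finite. So $\Gamma_0$ is a branch group. Its subgroup $\langle a,b,c,d\rangle$ acts faithfully on the binary subtree and is the first Grigorchuk group $\mathcal G$ \cite{Gr80}. Thus $\mathcal G$ satisfies the conditions of Corollary \ref{CoMain}, although Theorem \ref{ThTF} does not apply to it.
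\end{Rem}

\end{document}
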